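\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\bs}{\mathbf s}
\newcommand{\bt}{\mathbf t}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

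\title[Automorphisms of complex braid groups]{Automorphisms of complex braid groups and rigidity of the dual Garside structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The braid group of a well-generated complex reflection group is the group of fractions of a Garside monoid, the dual braid monoid. We show that in rank at least three this monoid can be recovered from the abstract group. More precisely, when the reflections have order two and form one conjugacy class, every isomorphism between two such braid groups is an isomorphism of dual monoids, up to conjugation and mirror image. We deduce that every automorphism comes from a linear or antilinear map normalising the reflection group. The method also applies to type $F_4$. This determines the automorphism groups of the Artin groups of types $E_6$, $E_7$, $E_8$, $F_4$, $H_3$, $H_4$, and of the braid groups of $G(e,e,n)$, $G_{24}$, $G_{27}$, $G_{29}$, $G_{33}$ and $G_{34}$. The main tool is the fact, proved here, that the Burau representation is faithful on every abelian subgroup of maximal rank.
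\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $W\subset\mathrm{GL}(V)$ be a finite complex reflection group and let $V^{\mathrm{reg}}$ be the complement of its reflecting hyperplanes. The braid group of $W$ is
\[
\B(W)=\pi_1(V^{\mathrm{reg}}/W).
\]
When $W$ is real, it is an Artin group of spherical type. It comes with distinguished generators, the braid reflections \cite{BMR}. If $W$ is irreducible and generated by $\dim V$ reflections, Bessis showed in \cite{BessisDual,BessisKP} that finitely many braid reflections generate a Garside monoid $\D(W)$ with group of fractions $\B(W)$, called the dual braid monoid. One may ask how much of this structure is remembered by the abstract group.

In rank two, little of it is. In \cite{Haladjian}, Haladjian attaches braid groups and dual monoids to a family of groups containing all irreducible complex reflection groups of rank two. He shows that all the members with three classes of reflecting hyperplanes have the same braid group, although their dual monoids have arbitrarily many atoms.

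In higher rank, many braid groups have been told apart by invariants (see \cite{Paris} and \cite{CM}, and \cite{GHP} for finite quotients), but much less is known about the isomorphisms themselves. Automorphism groups were computed by Dyer and Grossman in type $A_n$ \cite{DG}, by Charney and Crisp in type $B_n$ \cite{CC}, by Soroko in type $D_4$ \cite{Soroko}, and by Castel and Paris in type $D_n$ for $n\geq6$ \cite{CP}. These results use the relation of the groups with surfaces, which is not available in general: the Artin groups of type $E_n$ have no geometric embedding in a mapping class group \cite{Wajnryb}. To our knowledge, the problem was open for the exceptional Artin groups of rank at least three, and for every braid group of rank at least three which is not a finite index subgroup of an Artin group.

In this article, a \textbf{well-generated group} of rank $n$ is an irreducible complex reflection group in dimension $n$, generated by $n$ reflections, \emph{all of whose reflections have order two}. The last condition does not restrict the braid groups which occur \cite{OS}. For $n\geq3$, the well-generated groups with one conjugacy class of reflections are
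\begin{equation}\label{list}
A_n,\quad G(e,e,n)\ (e\geq2),\quad E_6,\ E_7,\ E_8,\quad H_3,\ H_4,\quad G_{24},\ G_{27},\ G_{29},\ G_{33},\ G_{34},
\end{equation}
where $G(2,2,n)=D_n$. The other ones are $B_n$ and $F_4$. Each of these groups is normalised by an antilinear bijection of $V$ (see \cite{MM}). Such a map induces an automorphism $\iota$ of $\B(W)$ sending braid reflections to inverses of braid reflections. We fix one and call it the \textbf{mirror}. For Artin groups, we take the automorphism inverting the standard generators.

Our main result is that the dual monoid is an invariant of the abstract group:

\begin{theorem}[Theorem \ref{Rigidity}]\label{RigidityIntro}
Let $W$ and $W'$ be groups of the list \eqref{list} and let $\varphi\colon\B(W)\to\B(W')$ be an isomorphism. Up to composing $\varphi$ with the mirror and with an inner automorphism, we have $\varphi(\D(W))=\D(W')$.
\end{theorem}

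In particular the group determines its braid reflections, up to inverting all of them. Let $N^\pm(W)$ be the group of linear or antilinear bijections of $V$ normalising $W$. It acts on $V^{\mathrm{reg}}/W$, and the subgroup $\C^\times W$ acts by maps homotopic to the identity. We deduce that there are no other automorphisms:

\begin{theorem}[Theorem \ref{OutThm}]\label{OutIntro}
For every group $W$ of the list \eqref{list}, the natural morphism $N^\pm(W)/\C^\times W\to\Out(\B(W))$ is an isomorphism.
\end{theorem}

\begin{theorem}[Theorem \ref{F4}]\label{F4Intro}
The outer automorphism group of the Artin group of type $F_4$ is isomorphic to $D_\infty\times\Z/2$.
\end{theorem}

The resulting groups are given in Table \ref{table}. For instance, every automorphism of an Artin group of type $E_6$, $E_7$, $E_8$, $H_3$ or $H_4$ is inner, or is the mirror followed by an inner automorphism.

\begin{table}[hbt]
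\centering
\begin{tabular}{|c|c|}
\hline
$W$ (rank $n\geq3$) & $\Out(\B(W))$\\
\hline
$A_n,\ E_6,\ E_7,\ E_8,\ H_3,\ H_4$ & $\Z/2$\\
$G_{24},\ G_{27},\ G_{29},\ G_{33},\ G_{34}$ & $\Z/2$\\
$G(e,e,n)$ with $(e,n)\neq(2,4),(3,3)$ & dihedral of order $2\gcd(e,n)$\\
$D_4$ & $\mathfrak S_3\times\Z/2$\\
$G(3,3,3)$ & $\mathfrak S_4$\\
$F_4$ & $D_\infty\times\Z/2$\\
\hline
\end{tabular}
\medskip
\caption{Outer automorphism groups of complex braid groups.}\label{table}
\end{table}

\begin{remark}
Two kinds of irreducible braid groups of rank at least three are not treated here. The first consists of the groups $\B(G(de,e,n))$ with $d\geq2$. They have finite index in the Artin group of type $B_n$, so the methods of \cite{CC} apply to them. The second is $\B(G_{31})$, for which we have no result.
\end{remark}

The proofs use no surfaces. They rest on the Burau representation, that is, the reflection representation of the Hecke algebra. It is not faithful in general \cite{Bigelow}, but it is faithful where we need it:

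\begin{theorem}[Theorem \ref{Flat}]\label{FlatIntro}
Let $W$ be a well-generated group of rank $n$. On every subgroup of $\B(W)$ isomorphic to $\Z^n$, the Burau representation is faithful and diagonalisable.
\end{theorem}

From this we show that an isomorphism carries one Burau representation to another. It then matches certain copies of $\Z^n$ in the two Garside lattices, and the transitivity of the Hurwitz action allows us to glue these matchings together. The argument is uniform for the list \eqref{list}, although some of the results it quotes were proved case by case.

Several ideas have earlier sources. Recognising twists through abelian subgroups of maximal rank is Ivanov's strategy for mapping class groups \cite{Ivanov}. Comparing a Garside order with inclusions of modules over a valuation ring is due to Krammer \cite{Krammer}. The relation between the Burau representation and dual normal forms was studied in type $A$ by Calvez and Ito \cite{CI}, and the projections $\Pi_w$ below go back to Brady and Watt \cite{BW}. Finally, Lemma \ref{Grid} is an order-theoretic analogue of the flat torus theorem (compare \cite{DL}).

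This article is organised as follows. In Section \ref{SecPrelim}, we recall what we need on dual monoids and describe the Burau representation in terms of simple elements. In Section \ref{SecFlat}, we study abelian subgroups of maximal rank. In Section \ref{SecRefl}, we determine the Burau eigenvalues of the image of a braid reflection under an embedding. Section \ref{SecRigid} contains the proof of Theorem \ref{RigidityIntro}, and Section \ref{SecOut} the computation of the automorphism groups.

\section{Dual braid monoids and the Burau representation}\label{SecPrelim}

In this section and the next, $W$ is a well-generated group of rank $n$ and $\B=\B(W)$. We fix a $W$-invariant Hermitian product on $V$.

\subsection{The dual braid monoid}
Let $h$ be the largest degree of $W$. Let $c\in W$ be a Coxeter element, that is, an element with an eigenvector in $V^{\mathrm{reg}}$ for the eigenvalue $e^{2i\pi/h}$. Denote by $\ell$ the reflection length, and write $u\preccurlyeq w$ if $\ell(u)+\ell(u^{-1}w)=\ell(w)$. We have $\ell(c)=n$.

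\begin{definition}
The \textbf{dual braid monoid} $\D=\D(W)$ has one generator $\bw$ for each $w\preccurlyeq c$, and the relations $\bu\mathbf v=\bw$ whenever $uv=w$ and $\ell(u)+\ell(v)=\ell(w)$. We write $\delta=\mathbf c$. The \textbf{atoms} are the elements $\bt$ where $t\preccurlyeq c$ is a reflection.
\end{definition}

For $w\preccurlyeq c$, let $W_w$ be the pointwise stabiliser of the fixed space $V^w$.

\begin{theorem}[\cite{BessisDual}, \cite{BC} and {\cite[Sections 7 and 8]{BessisKP}}]\label{Bessis}
The following hold:\\
(i) The monoid $\D$ is Garside, with Garside element $\delta$ and simple elements $\bw$. Its group of fractions is $\B$. The atoms are braid reflections, the element $\bw$ maps to $w$, and $\delta^h$ is the full twist.\\
(ii) The Hurwitz action is transitive on the decompositions of $c$ into $n$ reflections.\\
(iii) Each $w\preccurlyeq c$ is a Coxeter element of $W_w$. The element $\bw$ is the image of the corresponding Garside element under a parabolic embedding $\B(W_w)\to\B$ (see also \cite{GMM}).
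\end{theorem}

By (iii), the pure braid $\bw^{|W|}$ is a product of positive powers of the full twists of the irreducible factors of $W_w$. We only use the following consequence:
\begin{equation}\label{linking}
\text{the winding number of $\bw^{|W|}$ around a hyperplane $H$ is }
\begin{cases}>0&\text{if }V^w\subset H,\\ \ 0&\text{otherwise.}\end{cases}
\end{equation}

The length extends to a morphism $\ell\colon\B\to\Z$. For $x,y\in\B$, write $x\leq y$ if $x^{-1}y\in\D$. Then $(\B,\leq)$ is a lattice with finite intervals. Left multiplications and the right multiplication by $\delta$ are automorphisms of this lattice. The group $\B$ is torsion free of cohomological dimension at most $n$ \cite{CMW}, and its abelian subgroups are finitely generated \cite{LL}. Finally, the abelianisation of $\B$ is free on the conjugacy classes of braid reflections, which correspond to those of reflections, and $W$ is the quotient of $\B$ by their squares \cite{BMR}.

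\subsection{The Burau representation}
\begin{definition}
A \textbf{reflection module} is an irreducible $\C W$-module $U$ of dimension $n$ on which every reflection of $W$ acts as a reflection. For $w\preccurlyeq c$, we write $M_w=(1-w)U$.
\end{definition}

Let $c=t_1\cdots t_n$ be a product of $n$ reflections. By Theorem \ref{Bessis} (ii) the $t_i$ generate $W$, so their roots form a basis of $U$. It follows that $M_{t_1\cdots t_k}$ is spanned by the first $k$ roots. In particular $\dim M_w=\ell(w)$, we have $M_u\subset M_w$ for $u\preccurlyeq w$, and $1-c$ is invertible on $U$. Set $\Pi_w=(1-w)(1-c)^{-1}$.

\begin{proposition}\label{Burau}
Let $U$ be a reflection module and let $q$ be an indeterminate. The formula
\[
\rho_U(\bw)=1-\Pi_w(1-qc)
\]
defines a representation of $\B$ on $\C[q^{\pm1}]\otimes U$, which specialises to $U$ at $q=1$. The operator $\rho_U(\bw)$ acts as $qw$ on $M_w$ and trivially on the quotient by $M_w$.
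\end{proposition}

\begin{proof}
If $y$ is fixed by $w^{-1}c$, then $(1-c)y=(1-w)y$. These vectors fill $M_w$ for dimension reasons, so $\Pi_w$ is a projection onto $M_w$. If $y$ is fixed by $w$, then $(1-c)y=(1-cw^{-1})y$. Hence
\begin{equation}\label{kernel}
\ker\Pi_w=(1-c)U^w=M_{cw^{-1}}=cM_{w^{-1}c}.
\end{equation}
Consider a relation $\bu\mathbf v=\bw$. We have $v\preccurlyeq u^{-1}c$, so $\Pi_uc\Pi_v=0$ by \eqref{kernel}. Therefore
\[
\rho_U(\bu)\rho_U(\mathbf v)=1-(\Pi_u+\Pi_v-\Pi_u\Pi_v)(1-qc).
\]
At $q=1$ the left hand side is $uv=w$, so $\Pi_u+\Pi_v-\Pi_u\Pi_v=\Pi_w$ and the relation is respected. Finally $\Pi_wc=w-1+\Pi_w$, which gives the last assertion and shows that $\rho_U(\bw)$ is invertible.
\end{proof}

The \textbf{Burau representation} is $\rho=\rho_V$. Let $\OO=\C[[q]]$, let $K=\C((q))$ with its valuation $\nu$, and let $V_K=K\otimes V$. An \textbf{$\OO$-form} of $V_K$ is the $\OO$-span of a basis. For $x\in\B$, we define the $\OO$-form
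\[
\Lambda_x=\rho(x)(\OO\otimes V).
\]

\begin{lemma}\label{Local}
Let $x,y\in\B$. The following hold:\\
(i) We have $\Lambda_{x\delta}=q\Lambda_x$. If $x\leq y$, then $\Lambda_y\subset\Lambda_x$, with colength $\ell(y)-\ell(x)$.\\
(ii) The map $y\mapsto\Lambda_y$ is injective on the interval $[x,x\delta]$.
\end{lemma}

\begin{proof}
We have $\rho(\delta)=qc$. Moreover $\rho(\bw)$ has coefficients in $\OO$ and determinant of valuation $\ell(w)$, which gives (i). For (ii) we may assume $x=1$. The image of $\Lambda_{\bw}$ in $\Lambda_1/q\Lambda_1=V$ is $\ker\Pi_w=(1-c)V^w$. This space determines $V^w$, hence $M_w=(V^w)^\perp$, hence $\Pi_w$, hence $w=1-\Pi_w(1-c)$.
\end{proof}

We also use the following form of Fitting's lemma, obtained by applying Hensel's lemma to the characteristic polynomial.

\begin{lemma}\label{Fitting}
Let $g\in\mathrm{GL}(V_K)$ and let $\Lambda$ be an $\OO$-form with $g\Lambda\subset\Lambda$. Then $V_K=V^+\oplus V^0$, where both summands are $g$-stable and the eigenvalues of $g$ have positive valuation on $V^+$ and valuation zero on $V^0$. Moreover $\Lambda=(\Lambda\cap V^+)\oplus(\Lambda\cap V^0)$, and $\dim V^0$ is the rank of the large powers of $g$ on $\Lambda/q\Lambda$.
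\end{lemma}

\section{Abelian subgroups of maximal rank}\label{SecFlat}

Denote by $(\eps_1,\dots,\eps_n)$ the standard basis of $\Z^n$, and set $\eps=\eps_1+\dots+\eps_n$. The first goal of this section is the following theorem:

\begin{theorem}\label{Flat}
Let $A\subset\B$ be a free abelian group of rank $n$. There exist an injective morphism $\tau=(\tau_1,\dots,\tau_n)\colon A\to\Z^n$, an injective map $F\colon\Z^n\to\B$ and a basis $(e_1,\dots,e_n)$ of $V_K$ such that, for all $v\in\Z^n$, $a\in A$ and $i$:\\
(i) The element $F(v)^{-1}F(v+\eps_i)$ is an atom, $F(v+\eps)=F(v)\delta$ and $aF(v)=F(v+\tau(a))$.\\
(ii) We have $\Lambda_{F(v)}=\bigoplus_iq^{v_i}\OO e_i$, and $e_i$ is an eigenvector of $\rho(a)$ whose eigenvalue has valuation $\tau_i(a)$.\\
In particular, the restriction of $\rho$ to $A$ is faithful and diagonalisable.
\end{theorem}

A non-abelian group of finite cohomological dimension $n$ has a centre of cohomological dimension at most $n-1$ \cite[Theorem 8.8]{Bieri}. The centraliser of $A$ is thus abelian, and so it is free abelian of rank $n$. In the proof of Theorem \ref{Flat} we may therefore assume that $A$ is its own centraliser. In particular $\delta^h\in A$.

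\subsection{An invariant grid}

\begin{lemma}\label{Grid}
There exist injective maps $\tau$ and $F$ satisfying Theorem \ref{Flat} (i).
\end{lemma}

\begin{proof}
Let $a_1,\dots,a_n$ generate $A$. For $N$ large enough, the set
\[
Y=\{x\in\B\mid x\delta^{-N}\leq a_ix\leq x\delta^N\text{ for all }i\}
\]
is a non-empty sublattice of $\B$. It is stable under $A$ and under the right multiplication by $\delta^{\pm1}$. On $Y$, the tuple $(x^{-1}a_ix)_i$ takes finitely many values, and it determines the coset $Ax$. Thus $A\backslash Y$ is finite. Let $\mathcal E$ be the monoid of order-preserving maps $Y\to Y$ which commute with $A$ and with the right multiplication by $\delta$.

\smallskip\noindent
\underline{If $f\in\mathcal E$ satisfies $f(y)=ay$ and $f(y')=a'y'$ with $a,a'\in A$, then $a=a'$:}\\
Choose $r$ with $y\delta^{-r}\leq y'\leq y\delta^r$. Applying $f^k$ shows that $(a^{-1}a')^ky'$ lies in the finite interval $[y\delta^{-r},y\delta^r]$ for all $k\geq0$. Since $A$ is torsion free, we get $a=a'$.

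\smallskip\noindent
\underline{Construction of a lattice-ordered group:}\\
Choose $f\in\mathcal E$ such that $Y_0=f(Y)$ has as few $A$-orbits as possible. Replacing $f$ by a power, we may assume that it fixes each orbit in $Y_0$. By the first step it then acts on $Y_0$ as one element $a\in A$. Replacing $f$ by $a^{-1}f$, we may assume that $f$ is a retraction onto $Y_0$. Then $Y_0$ is a lattice for the induced order, with operations $f(x\vee y)$ and $f(x\wedge y)$.

Let $G$ be the monoid of order-preserving maps $Y_0\to Y_0$ commuting with $A$ and $\delta$. For $g\in G$ we have $gf\in\mathcal E$, so $g$ is onto by minimality and permutes the finite set $A\backslash Y_0$. By the first step, this permutation is trivial only if $g\in A$. Hence every $g$ has a power in $A$, and $G$ is a group containing $A$ as a central subgroup of finite index. For the pointwise order, $G$ is a lattice-ordered group, so it is torsion free. Its commutator subgroup is finite by Schur's theorem, hence trivial. Thus $G$ is free abelian of rank $n$. It acts freely on $Y_0$, because $A$ does.

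\smallskip\noindent
\underline{Conclusion:}\\
Fix $y\in Y_0$. The map $F\colon g\mapsto g(y)$ is injective and increasing, so the positive elements of $G$ satisfy the descending chain condition. By a theorem of Birkhoff \cite[Chapter XIII]{Birkhoff}, the ordered group $G$ is $\Z^n$ with the product order. Let $\tau$ be the inclusion of $A$, and let $d\in\Z^n$ be the right multiplication by $\delta$. By definition of $Y$, every element of $A$ is bounded by a multiple of $d$, so $d_i\geq1$ for all $i$. A maximal chain from $v$ to $v+d$ has $\sum d_i$ steps. It is sent to a strictly increasing chain from $F(v)$ to $F(v)\delta$, which has at most $n$ steps. Hence $d=\eps$ and each step is an atom.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Flat}]
Write $\Lambda_v$ for $\Lambda_{F(v)}$. For $i\neq j$, Lemma \ref{Local} shows that $\Lambda_{v+\eps_i}$ and $\Lambda_{v+\eps_j}$ are distinct of colength one in $\Lambda_v$, so their sum is $\Lambda_v$. More generally, we claim that
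\begin{equation}\label{sum}
\Lambda_{v+u}+\Lambda_{v+u'}=\Lambda_v\qquad\text{for all $u,u'\geq0$ with disjoint supports.}
\end{equation}
We use induction on the sum of the coordinates of $u+u'$. By symmetry we may assume that $u'\neq0$ and $u=u_1+u_2$ with $u_1,u_2>0$. The left hand side contains $\Lambda_{v+u_1+u_2}+\Lambda_{v+u_1+u'}=\Lambda_{v+u_1}$, hence it contains $\Lambda_{v+u_1}+\Lambda_{v+u'}=\Lambda_v$.

Let $r>0$ be a multiple of $h$ with $r\Z^n\subset\tau(A)$, and let $\gamma_i=\tau^{-1}(r\eps_i)$. By \eqref{sum}, for all $k\geq1$ we have
\[
\rho(\gamma_i)^k\Lambda_v+q\Lambda_v=\Lambda_{v+kr\eps_i}+\Lambda_{v+\eps}=\Lambda_{v+\eps_i}.
\]
Thus the space $V^+$ attached to $\rho(\gamma_i)$ by Lemma \ref{Fitting} is a line $E_i$. It is stable under $A$, and the eigenvalue of $\rho(\gamma_i)$ on it has valuation $\ell(\gamma_i)=r$. Since $\rho(\gamma_1\cdots\gamma_n)=\rho(\delta^r)=q^r$, the other $\rho(\gamma_j)$ act on $E_i$ by units of $\OO$. Therefore $V_K=\bigoplus_iE_i$, and Lemma \ref{Fitting} gives $\Lambda_v=\bigoplus_i(\Lambda_v\cap E_i)$.

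Passing from $v$ to $v+\eps_i$ multiplies one of these summands by $q$. After $r$ such steps only the $i$-th summand has changed, so each step changes that one. Taking for $e_i$ a generator of $\Lambda_0\cap E_i$ gives (ii).
\end{proof}

\subsection{Adjacent grids}
The map $x\mapsto\Lambda_x$ need not be injective on $\B$. The next proposition shows that it is injective on a set large enough to contain two grids with $n-2$ common directions.

\begin{proposition}\label{Wall}
Let $\gamma_1,\dots,\gamma_{n-2}$ be commuting elements of $\B$. Assume that $V_K=E_0\oplus E_1\oplus\dots\oplus E_{n-2}$, where $E_1,\dots,E_{n-2}$ are lines. Assume also that $\rho(\gamma_i)$ acts on each $E_j$ by a scalar, of positive valuation if $j=i$ and of valuation zero otherwise. Then $x\mapsto\Lambda_x$ is injective on
\[
Z=\{x\in\B\mid x\leq\gamma_ix\text{ for all }i\}.
\]
\end{proposition}

\begin{proof}
The set $Z$ is a sublattice, stable under the $\gamma_i^{\pm1}$ on the left and $\delta^{\pm1}$ on the right. For $x\in Z$, Lemma \ref{Fitting} gives
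\[
\Lambda_x=(\Lambda_x\cap E_0)\oplus\bigoplus_{i\geq1}q^{p_i(x)}\OO e_i,
\]
where $e_i$ is a fixed basis vector of $E_i$.

\smallskip\noindent
\underline{Unit translations:}
Define order-preserving maps $Z\to Z$ by
\[
\phi_i(x)=x\delta\wedge\gamma_ix\qquad\text{and}\qquad\psi_i(x)=x\delta^{-1}\vee\gamma_i^{-1}x.
\]
Since $x<\gamma_ix$, we have $x<\phi_i(x)$. The form $\Lambda_{\phi_i(x)}$ contains $q\Lambda_x+\rho(\gamma_i)\Lambda_x$, which has colength one in $\Lambda_x$, so the two are equal. Thus $\phi_i$ adds one to $\ell$ and to $p_i$, and leaves the other summands unchanged. In the same way, $\psi_i$ subtracts one from them. The elements $x$ and $\psi_i\phi_i(x)$ lie in $[\phi_i(x)\delta^{-1},\phi_i(x)]$, so they are equal by Lemma \ref{Local} (ii). Similarly $\phi_i\psi_i(x)=x$. Hence $\phi_i$ is an automorphism of $Z$. Moreover, for $x\leq y\leq x\delta$ in $Z$,
\begin{equation}\label{key}
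\phi_i(x)\not\leq y\quad\Longrightarrow\quad y\vee\phi_i(x)=\phi_i(y)\ \text{ and }\ p_i(y)=p_i(x).
\end{equation}
Indeed $y<y\vee\phi_i(x)\leq\phi_i(y)$ gives the first equality. It implies $\phi_i(y)\leq x\delta$, which gives the second.

\smallskip\noindent
\underline{If $x$ and $y$ cover $u$ in $Z$, then $\Lambda_{x\vee y}=\Lambda_x\cap\Lambda_y$:}\\
We may assume $x\neq y$. We have $x,y\leq u\delta$, because $x\wedge u\delta$ and $y\wedge u\delta$ are larger than $u$. If $x$ or $y$ is some $\phi_i(u)$, the assertion follows from \eqref{key}. Otherwise \eqref{key} gives $p_i(x)=p_i(y)=p_i(u)$ for all $i$. Let $\phi=\phi_{n-2}\cdots\phi_1$. Applying \eqref{key} successively to the pairs $(\phi_{i-1}\cdots\phi_1(x),u\delta)$, we get $\phi(x)\leq u\delta$, and likewise $\phi(y)\leq u\delta$. Thus $x$ and $y$ lie below $u'=\phi^{-1}(u\delta)$, which has length $\ell(u)+2$. They both have length $\ell(u)+1$, so $x\vee y=u'$. By Lemma \ref{Local} (ii) we have $\Lambda_x\neq\Lambda_y$, hence $\Lambda_x\cap\Lambda_y=\Lambda_{u'}$.

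\smallskip\noindent
\underline{For all $x,y\in Z$, we have $\Lambda_{x\vee y}=\Lambda_x\cap\Lambda_y$:}\\
Let $u\in Z$ be a lower bound of $x$ and $y$. We use induction on $\ell(x\vee y)-\ell(u)$, and we may assume $u\neq x,y$. Choose covers $x_1\leq x$ and $y_1\leq y$ of $u$, and let $z=x_1\vee y_1$. The induction hypothesis with lower bound $x_1$ gives $\Lambda_{x\vee z}=\Lambda_x\cap\Lambda_z=\Lambda_x\cap\Lambda_{y_1}$. With lower bound $y_1$, it then gives $\Lambda_{x\vee y}=\Lambda_{x\vee z}\cap\Lambda_y=\Lambda_x\cap\Lambda_y$.

\smallskip
Finally, if $\Lambda_x=\Lambda_y$, then $x$, $y$ and $x\vee y$ have the same length, so they are equal.
\end{proof}

\section{Images of braid reflections}\label{SecRefl}

In this section and the next, $W$ and $W'$ are well-generated groups of the same rank $n\geq3$. Objects attached to $W'$ are written $\B'$, $\D'$, $\delta'$, $\rho'$ and $V'$. The goal of this section is to show the following proposition:

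\begin{proposition}\label{Pseudo}
Let $\varphi\colon\B\to\B'$ be an injective morphism and let $\bt$ be an atom of $\D$. Then $\rho'(\varphi(\bt))$ is diagonalisable over $K$. It has two eigenvalues, of multiplicities $n-1$ and $1$, and their valuations are different.
\end{proposition}

\subsection{Abelian subgroups attached to maximal chains}
Let $m=|W|$. If $u\preccurlyeq w\preccurlyeq c$ and $u'=w^{-1}uw$, then $u'\preccurlyeq w$ and $\bu\bw=\bw\bu'$. Therefore $\bw^m$ commutes with $\bu$.

\begin{notation}
For a maximal chain $C=(1=w_0\prec w_1\prec\dots\prec w_n=c)$, we write $z_k=\bw_k^m$ and $A_C=\langle\bw_1,z_2,\dots,z_n\rangle$. For $1\leq k\leq n-1$, we denote by $A_{C,k}$ the subgroup obtained by omitting the $k$-th of these generators.
\end{notation}

By Proposition \ref{Burau}, for every reflection module $U$,
\begin{equation}\label{eigen}
\text{$\rho_U(z_k)$ is diagonalisable with eigenvalues in $\{q^m,1\}$, and its $q^m$-eigenspace is $M_{w_k}$.}
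\end{equation}
In particular $A_C$ is free abelian of rank $n$. It follows that $n$ is the largest rank of an abelian subgroup of $\B$, so it is an invariant of the group.

\begin{definition}
Two maximal chains are \textbf{$k$-adjacent} if they differ exactly in their $k$-th terms. A maximal chain is \textbf{irreducible} if $W_{w_k}$ acts irreducibly on $M_{w_k}\subset V$ for all $k\geq1$.
\end{definition}

A Hurwitz move replaces a chain by an adjacent one. Hence every maximal chain has a $k$-adjacent chain for each $1\leq k\leq n-1$, and by Theorem \ref{Bessis} (ii) any two maximal chains are joined by a sequence of adjacencies.

\begin{lemma}\label{Chains}
Every reflection $t\preccurlyeq c$ is the term $w_1$ of an irreducible chain.
\end{lemma}

\begin{proof}
Assume that $w_k\neq c$ has been constructed, and write $w_k^{-1}c$ as a product of $n-k$ reflections. Since $W$ is irreducible, the root of one of them, say $s$, is not orthogonal to $M_{w_k}$. Then $w_{k+1}=w_ks\preccurlyeq c$, and $\langle W_{w_k},s\rangle$ acts irreducibly on $M_{w_{k+1}}$.
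\end{proof}

\begin{lemma}\label{Commutator}
Let $C$ be an irreducible chain, and let $w_k'$ be the $k$-th term of a $k$-adjacent chain. Set $z_k'=(\bw_k')^m$ and $y_k=[z_k,z_k']$. Then $\langle A_{C,k},y_k\rangle$ is free abelian of rank $n$.
\end{lemma}

\begin{proof}
Both $z_k$ and $z_k'$ centralise $A_{C,k}$.

\smallskip\noindent
\underline{We have $y_k\neq1$:}
Otherwise $\langle z_1,\dots,z_n,z_k'\rangle$ is free abelian of rank $n$, and $\rho$ is faithful on it by Theorem \ref{Flat}. The spaces $M_{w_k}$ and $M_{w_k'}$ are distinct, as we saw in the proof of Lemma \ref{Local}. Their intersection is thus $M_{w_{k-1}}$ and their sum is $M_{w_{k+1}}$. Using \eqref{eigen} in a common eigenbasis, we get
\[
z_kz_k'=z_{k-1}z_{k+1}.
\]
By \eqref{linking}, every root of $W_{w_{k+1}}$ then lies in $M_{w_k}$ or in $M_{w_k'}$. Now the roots of $W_{w_{k+1}}$ outside $M_{w_k}$ span a non-zero subspace. This subspace is stable under their own reflections, and also under the reflections with root in $M_{w_k}$, which permute them. By irreducibility it is $M_{w_{k+1}}$. But it is contained in $M_{w_k'}$, a contradiction.

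\smallskip\noindent
\underline{No non-trivial power of $y_k$ lies in $A_{C,k}$:}
For $i\neq k$, the space $M_{w_i}$ is stable under $\rho(z_k)$ and $\rho(z_k')$, so $\rho(y_k)$ has determinant one on it. On the other hand, the determinant of $\rho(z_j)$ on $M_{w_i}$ is $q^{m\min(i,j)}$, and the matrix $(\min(i,j))_{i,j\neq k}$ is positive definite. Hence a power of $y_k$ lying in $A_{C,k}$ is trivial. Since $\B$ is torsion free, the lemma follows.
\end{proof}

\subsection{Eigenvalues of the image of an atom}

\begin{proof}[Proof of Proposition \ref{Pseudo}]
Write $\sigma=\rho'\circ\varphi$. Choose an irreducible chain $C$ with $w_1=t$, and for each $1\leq k\leq n-1$ choose $z_k'$ and $y_k$ as in Lemma \ref{Commutator}. By Theorem \ref{Flat}, the group $\sigma(A_C)$ is diagonal in a basis $(e_1,\dots,e_n)$. We denote its characters by $\chi_1,\dots,\chi_n$. Their valuations $\tau_1,\dots,\tau_n$ form a basis of $\mathrm{Hom}(A_C,\Q)$.

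\smallskip\noindent
\underline{A tree on $\{1,\dots,n\}$:}
By Lemma \ref{Commutator} and Theorem \ref{Flat}, the operator $\sigma(y_k)$ is diagonalisable and different from $1$. Hence $\sigma(z_k')$ is not diagonal in the basis $(e_i)$. Since it commutes with $\sigma(A_{C,k})$, two characters $\chi_i$ and $\chi_j$ agree on $A_{C,k}$. The linear forms vanishing on $A_{C,k}$ form a line, which is therefore spanned by $\tau_i-\tau_j$. In particular the pair $I_k=\{i,j\}$ is unique. These $n-1$ lines are independent, so $I_1,\dots,I_{n-1}$ are the edges of a tree on $\{1,\dots,n\}$.

Let $P_k=Ke_i\oplus Ke_j$. The eigenspaces of $\sigma(A_{C,k})$ are $P_k$ and $n-2$ lines, and they are stable under $\sigma(z_k)$ and $\sigma(z_k')$. Thus $\sigma(y_k)$ is trivial on these lines. On $P_k$ it is diagonalisable, non-trivial and of determinant one, so it has no non-zero fixed vector there. In particular $P_k$ is the image of $\sigma(y_k)-1$.

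\smallskip\noindent
\underline{The tree is a path:}
Let $j\leq k-2$. The elements $z_j$ and $z_j'$ commute with $z_k$ and $z_k'$, since $w_j,w_j'\preccurlyeq w_{k-1}$. Therefore $\sigma(z_j)$ and $\sigma(z_j')$ stabilise $P_k$. On this plane they commute with two non-commuting operators, so they are scalars. Hence $\sigma(y_j)$ is trivial on $P_k$, and $P_j\cap P_k=0$. This shows that two edges can meet only if their indices are consecutive. As the tree is connected, any two consecutive edges do meet.

\smallskip
The edges $I_2,\dots,I_{n-1}$ thus form a connected graph on $n-1$ vertices. For $k\geq2$ we have $\bt\in A_{C,k}$, so $\chi_i(\bt)$ is constant on these vertices. Finally, write $I_1=\{i,j\}$. The form $\tau_i-\tau_j$ is non-zero and vanishes on $A_{C,1}$, so it does not vanish on $\bt$. The remaining eigenvalue therefore has a different valuation.
\end{proof}

\section{Rigidity of the dual monoid}\label{SecRigid}

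The goal of this section is to show the following theorem:

\begin{theorem}\label{Rigidity}
Let $W$ and $W'$ be groups of the list \eqref{list} and let $\varphi\colon\B\to\B'$ be an isomorphism. There exist $x\in\B'$ and $j\in\{0,1\}$ such that $x^{-1}\varphi(\iota^j(\D))x=\D'$.
\end{theorem}

For the moment, we allow $W$ and $W'$ to be any well-generated groups of rank $n\geq3$.

\begin{notation}\label{Params}
Let $\varphi\colon\B\to\B'$ be an isomorphism. For an atom $\bt$, denote by $\lambda(\bt)$ the multiple eigenvalue of $\rho'(\varphi(\bt))$ and by $-\lambda(\bt)Q(\bt)$ the simple one. By Proposition \ref{Pseudo} we have $\nu(Q(\bt))\neq0$. Both numbers depend only on the conjugacy class of $\bt$, so $\lambda$ extends to a morphism $\B\to K^\times$. We set
\[
\rho_\varphi=\lambda^{-1}\cdot(\rho'\circ\varphi)\qquad\text{and}\qquad a(\bt)=\nu(\lambda(\bt)).
\]
\end{notation}

The representation $\rho_\varphi$ is absolutely irreducible, because $\rho'$ is irreducible at $q=1$ and $\varphi$ is onto.

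\subsection{Identifying the representation}

\begin{lemma}\label{Identify}
Assume that $Q=Q(\bt)$ does not depend on the atom $\bt$. Then there is a reflection module $U$ of $W$ such that $\rho_\varphi$ is isomorphic to the representation obtained from $\rho_U$ by substituting $Q$ for $q$. Moreover $\nu(Q)=\pm1$.
\end{lemma}

\begin{proof}
The element $Q$ is transcendental over $\C$. Both $\rho_\varphi$ and the representations $\rho_U|_{q=Q}$ factor through the Hecke algebra
\[
\mathcal H=\C[Q^{\pm1}]\B/\bigl((\bt-1)(\bt+Q)\bigr).
\]
This algebra is free of rank $|W|$ over $\C[Q^{\pm1}]$ (see \cite{Etingof}) and specialises to $\C W$ at $Q=1$. By Tits' deformation theorem \cite[Theorem 7.4.6]{GP}, specialising characters at $Q=1$ gives a bijection between the irreducible representations of $\mathcal H$ over an algebraic closure of $\C(Q)$ and those of $W$.

Let $U$ correspond to $\rho_\varphi$. Since $\tr\rho_\varphi(\bt)=n-1-Q$, each reflection has trace $n-2$ on $U$, so $U$ is a reflection module. The representation $\rho_U|_{q=Q}$ also corresponds to $U$. Hence it is isomorphic to $\rho_\varphi$, and since both are defined over $K$ they are isomorphic over $K$.

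For every $b\in\B$, the element $\tr\rho'(\varphi(b))\,\tr\rho'(\varphi(b)^{-1})$ is therefore a Laurent polynomial in $Q$. When $\varphi(b)$ is an atom of $\D'$, it equals $(n-1-q)(n-1-q^{-1})$, which has valuation $-1$. Thus $\nu(Q)$ divides $1$.
\end{proof}

Replacing $\varphi$ by $\varphi\circ\iota$ replaces $Q$ by $Q^{-1}$, so it is enough to treat the case $\nu(Q)=1$.

\subsection{Gluing the grids}

\begin{proposition}\label{Glue}
Assume that $Q=Q(\bt)$ does not depend on $\bt$ and that $\nu(Q)=1$. There exists $x\in\B'$ such that, for every atom $\bt$ of $\D$, we have
\[
x^{-1}\varphi(\bt)x=\bt'\,\delta'^{\,a(\bt)}\qquad\text{for some atom $\bt'$ of $\D'$.}
\]
\end{proposition}

\begin{proof}
Let $\Lambda$ be the $\OO$-form of $V'_K$ corresponding to $\OO\otimes U$ under the isomorphism of Lemma \ref{Identify}. Since $Q\in\OO$, it is stable under $\rho_\varphi(\D)$.

\smallskip\noindent
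\underline{An element $x_C$ for each maximal chain $C$:}
By \eqref{eigen}, the group $\rho_\varphi(A_C)$ has $n$ eigenlines $E_1,\dots,E_n$, where $z_k$ acts on $E_i$ by $Q^m$ if $i\leq k$ and by $1$ otherwise. By Lemma \ref{Fitting}, we have $\Lambda=\bigoplus_i(\Lambda\cap E_i)$. Apply Theorem \ref{Flat} to $\varphi(A_C)\subset\B'$, and let $F_C$ and $\tau$ be the resulting maps. After renumbering we have $E_i=Ke_i$. Hence there is $v\in\Z^n$ such that $x_C=F_C(v)$ satisfies $\Lambda_{x_C}=\Lambda$.

\smallskip\noindent
\underline{The element $x_C$ does not depend on $C$:}
It is enough to compare two $k$-adjacent chains $C$ and $\tilde C$. We have $A_{C,k}=A_{\tilde C,k}$. The eigenspaces of this group are the plane $E_k\oplus E_{k+1}$ and the lines $E_i$ with $i\neq k,k+1$, so they are the same for both chains. The group $\tau(\varphi(A_{C,k}))$ has rank $n-1$ and lies in $\{v\in\Z^n\mid v_k=v_{k+1}\}$. For each $i\neq k,k+1$, we can therefore find $\gamma_i\in\varphi(A_{C,k})$ such that $\tau(\gamma_i)$ is a positive multiple of $\eps_i$.

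By Theorem \ref{Flat} (ii), the vector $\tau(\gamma_i)$ consists of the valuations of the eigenvalues of $\rho'(\gamma_i)$. Thus the $\gamma_i$ satisfy the assumptions of Proposition \ref{Wall}, and they act on the grid $F_{\tilde C}$ by the same translations as on $F_C$. In particular $x_C\leq\gamma_ix_C$ and $x_{\tilde C}\leq\gamma_ix_{\tilde C}$. Since $\Lambda_{x_C}=\Lambda_{x_{\tilde C}}$, Proposition \ref{Wall} gives $x_C=x_{\tilde C}$.

\smallskip\noindent
\underline{Conclusion:}
Let $x$ be this common element and let $\bt$ be an atom. Choose $C$ with $w_1=t$. Then $\rho_\varphi(\bt)$ acts by $-Q$ on $E_1$ and trivially on the other lines, so $\tau(\varphi(\bt))=\eps_1+a(\bt)\eps$. Writing $x=F_C(v)$, we get
\[
\varphi(\bt)x=F_C(v+\eps_1)\,\delta'^{\,a(\bt)},
\]
and $x^{-1}F_C(v+\eps_1)$ is an atom.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Rigidity}]
The groups $W$ and $W'$ have the same rank, since it is an invariant of the braid group. All atoms of $\D$ are conjugate, so Lemma \ref{Identify} applies. After composing with the mirror if necessary, Proposition \ref{Glue} applies as well, and it gives $\ell(\varphi(\bt))=1+na(\bt)$. Both abelianisations are infinite cyclic, so $\ell(\varphi(\bt))=\pm1$. Since $n\geq3$, we get $a(\bt)=0$.

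Thus $b\mapsto x^{-1}\varphi(b)x$ sends the atoms of $\D$ injectively to atoms of $\D'$. The same argument for $\varphi^{-1}$ shows that $\D'$ has no more atoms than $\D$. This map is therefore a bijection on atoms, and it sends $\D$ onto $\D'$.
\end{proof}

\section{Automorphism groups}\label{SecOut}

\subsection{Groups with one class of reflections}

\begin{theorem}\label{OutThm}
Let $W$ be a group of the list \eqref{list}. The natural morphism $N^\pm(W)/\C^\times W\to\Out(\B)$ is an isomorphism.
\end{theorem}

It remains to describe the automorphisms of $\D$. Let $N(W)$ be the normaliser of $W$ in $\mathrm{GL}(V)$. Every automorphism of $\D$ permutes the atoms and fixes their least common multiple $\delta$. It thus induces an automorphism of $W$ which preserves the reflections and fixes $c$.

\begin{lemma}\label{MonoidAut}
Let $W$ be a well-generated group and let $\theta$ be an automorphism of $\D$. The following hold:\\
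(i) The induced automorphism $\bar\theta$ of $W$ is the conjugation by an element of $N(W)$.\\
(ii) If $\bar\theta$ is inner, then $\theta$ is the conjugation by a power of $\delta$.
\end{lemma}

\begin{proof}
Let $\chi$ be the character of $V$. Since $\bar\theta$ preserves the reflections, the character $\chi\circ\bar\theta$ is a Galois conjugate of $\chi$ \cite{MM}. The field generated by the values of $\chi$ is generated by the coefficients of the characteristic polynomial of $c$ (see \cite{RRS}). As $\bar\theta(c)=c$, we get $\chi\circ\bar\theta=\chi$, which is (i).

The centraliser of $c$ in $W$ is $\langle c\rangle$ by Springer's theory \cite{Springer}. In case (ii), the automorphism $\bar\theta$ is therefore the conjugation by some $c^j$. Since the simple elements inject into $W$, the automorphism $\theta$ is the conjugation by $\delta^j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{OutThm}]
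An antilinear map acts by $-1$ on the abelianisation of $\B$, so it is not in the kernel. A linear map in the kernel induces an inner automorphism of $W$, so it lies in $\C^\times W$ by Schur's lemma. This proves injectivity.

By Theorem \ref{Rigidity}, it remains to show that the class of an automorphism $\theta$ of $\D$ is in the image. Let $g\in N(W)$ be given by Lemma \ref{MonoidAut} (i). The outer automorphism induced by $g$ preserves $\ell$, so by Theorem \ref{Rigidity} it is represented by an automorphism $\theta_g$ of $\D$. Then $\theta_g^{-1}\theta$ induces an inner automorphism of $W$, hence it is inner by Lemma \ref{MonoidAut} (ii).
\end{proof}

\begin{remark}
The groups $N(W)/\C^\times W$ are known \cite[Section 3]{BMM}. For $G(e,e,n)$, this group is cyclic of order $\gcd(e,n)$, generated by $\mathrm{diag}(e^{2i\pi/e},1,\dots,1)$, with two exceptions: it is $\mathfrak S_3$ for $D_4$ and $\mathfrak A_4$ for $G(3,3,3)$. It is trivial for the other groups of the list \eqref{list}. Complex conjugation inverts the above diagonal matrix, and it commutes with the real diagram automorphisms of $D_4$. This gives the corresponding lines of Table \ref{table}.
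\end{remark}

\subsection{The Artin group of type \texorpdfstring{$F_4$}{F4}}
Let $W=F_4$. Let $\bs_1,\dots,\bs_4$ be the standard generators of $\B$, numbered along the Dynkin diagram, and take $\delta=\bs_1\bs_2\bs_3\bs_4$. The eigenvalues of $c$ are the primitive twelfth roots of unity, and $z=\delta^6$ generates the centre of $\B$. The assignment
\[
\kappa(\bs_i)=\bs_iz\quad(i=1,2),\qquad\kappa(\bs_i)=\bs_iz^{-1}\quad(i=3,4)
\]
defines an automorphism fixing $z$. We denote by $\omega$ the diagram automorphism $\bs_i\mapsto\bs_{5-i}$, which comes from the non-trivial element of $N(W)/\C^\times W$.

\begin{theorem}\label{F4}
We have $\Out(\B)=\langle\kappa,\omega\rangle\times\langle\iota\rangle\cong D_\infty\times\Z/2$.
\end{theorem}

\begin{lemma}\label{F4Params}
Let $\varphi$ be an automorphism of $\B$. With Notation \ref{Params}, the element $Q(\bt)$ does not depend on $\bt$. Moreover, at $q=1$, the operator $\rho(\varphi(\bt))$ is a reflection up to sign.
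\end{lemma}

\begin{proof}
The two eigenvalues of $\rho(\varphi(\bt))$ have different multiplicities, so they lie in $\C(q)$. They and their inverses are integral over $\C[q^{\pm1}]$, so they are monomials. At $q=1$ they are eigenvalues of an element of the Weyl group, and they are rational, hence equal to $\pm1$. If they were equal, then two of the $\bs_i$ would act trivially in $\rho_\varphi$ at $q=1$ and the other two would act by reflections or trivially, contradicting irreducibility. This proves the second assertion, and shows that $Q(\bs_2)=q^k$ and $Q(\bs_3)=q^{k'}$ for some integers $k$ and $k'$.

Write $\rho_\varphi(\bs_i)=1-\alpha_i\otimes f_i$, with a vector $\alpha_i$ and a linear form $f_i$ defined over $\C[q^{\pm1}]$. By irreducibility at $q=1$, the $\alpha_i$ are linearly independent. Hence $f_i(\alpha_j)=0$ for $|i-j|\geq2$. Again by irreducibility at $q=1$, the elements $\bs_2$ and $\bs_3$ act irreducibly on the plane spanned by $\alpha_2$ and $\alpha_3$. There $(\bs_2\bs_3)^2$ is a scalar and $\bs_2\bs_3$ is not, so $\bs_2\bs_3$ has trace zero. This reads
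\[
f_2(\alpha_3)f_3(\alpha_2)=q^k+q^{k'}.
\]
Assume $k\neq k'$. Then $q^k+q^{k'}$ has a root $q_0\neq0$ which is not a primitive twelfth root of unity: with $d=|k-k'|$, take $q_0=e^{i\pi/d}$ if $d\neq6$ and $q_0=i$ if $d=6$. At $q_0$, the span of $\alpha_1,\alpha_2$ or that of $\alpha_3,\alpha_4$ is a submodule, and it follows that $\rho_\varphi$ is reducible. Hence $\rho$ is reducible at $q_0$.

Now write $\rho(\bs_i)=1-\beta_i\otimes g_i$, where the $\beta_i$ are the simple roots. By Proposition \ref{Burau}, the forms $g_i$ are a basis at $q_0$, because $1-q_0c$ is invertible. Comparing traces of $\rho(\bs_i\bs_{i+1})$ shows that the products $g_i(\beta_{i+1})g_{i+1}(\beta_i)$ are $q$, $2q$ and $q$. A non-zero submodule at $q_0$ therefore contains one $\beta_i$, and then all of them. This contradiction shows that $k=k'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{F4}]
Let $\varphi$ be an automorphism. By Lemmas \ref{F4Params} and \ref{Identify} and Proposition \ref{Glue}, after composing with the mirror and with an inner automorphism we may assume that $\varphi(\bt)=\bt'\delta^{a(\bt)}$ for every atom $\bt$. By Lemma \ref{F4Params}, the element $t'c^{a(\bt)}$ is a reflection up to sign. Thus $c^{a(\bt)}$ is a product of two reflections up to sign, and it has an eigenvalue $\pm1$. This forces $a(\bt)\in6\Z$, so $\delta^{a(\bt)}$ is central.

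Hence $\bt\mapsto\bt'$ defines an endomorphism $\theta$ of $\B$. If $\theta(\bt_1)=\theta(\bt_2)$, then $\bt_1\bt_2^{-1}$ is central of length zero, hence trivial. Thus $\theta$ permutes the atoms and is an automorphism of $\D$. Writing $a(\bs_2)=6j$ and $a(\bs_3)=6j'$, we get $\varphi(z)=z^{1+12(j+j')}$. This element generates the centre, so $j'=-j$ and $\varphi=\theta\kappa^j$.

Apply this to $\omega$. Since $\omega$ sends atoms to elements of length one, it is represented in $\Out(\B)$ by an automorphism of $\D$. By Lemma \ref{MonoidAut}, the class of $\theta$ is therefore trivial or equal to that of $\omega$. Thus $\kappa$, $\omega$ and $\iota$ generate $\Out(\B)$.

Finally, the involution $\iota$ commutes with $\kappa$ and $\omega$, and $\omega\kappa\omega=\kappa^{-1}$. These relations define $D_\infty\times\Z/2$. This group acts faithfully on the abelianisation $\Z^2$ of $\B$, which concludes the proof.
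\end{proof}

\end{document}
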